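\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\bU}{\mathbf U}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Blow-up for the Ishimori equation]{Finite time blow-up for the Ishimori equation with zero coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the hyperbolic-elliptic Ishimori equation with coupling constant $b=0$, that is, the hyperbolic Schr\"odinger map equation
$$\partial_t s=s\times(\partial_{x_1}^2-\partial_{x_2}^2)s,\qquad s(t):\R^2\to\mathbb S^2 .$$
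Data that are small in $\dot H^1$ are known to give global solutions. We construct Schwartz data, uniformly as close to a constant as we please, whose solutions blow up in finite time. The Dirichlet energy tends to infinity along a null segment, while the map stays H\"older continuous. The same holds when the target is the hyperbolic plane. The singularity is produced by an infinite cascade of resonant four-wave interactions.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the large data problem for the hyperbolic-elliptic Ishimori equation
\begin{equation}\label{Ish}
\begin{cases}
\partial_t s=s\times\square_x s+b(\phi_{x_1}s_{x_2}+\phi_{x_2}s_{x_1}),\\
\Delta\phi=2s\cdot(s_{x_1}\times s_{x_2}),\\
s(0)=s_0 .
\end{cases}
\end{equation}
Here $\square_x=\partial_{x_1}^2-\partial_{x_2}^2$, $b\in\R$, and $s(t)$ maps $\R^2$ to $\mathbb S^2$. Ishimori \cite{I} proposed the system as a planar spin model with vortices, and it is integrable for $b=1$. For $b=0$ the potential drops out, and \eqref{Ish} is known as the hyperbolic Heisenberg equation or the hyperbolic Schr\"odinger map equation.

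The Cauchy problem was studied by Soyeur \cite S, and at lower regularity by Kenig and Nahmod \cite{KN}. Y.~Wang \cite{YW} obtained a Lipschitz local flow for small data in $H^\sigma$, $\sigma>3/2$. Global existence for small data in the critical space $\dot H^1$ was proved by Bejenaru, Ionescu and Kenig \cite{BIK} for $b=1$, and recently by Zhang and Zhou \cite{ZZ} for every $b$. These results leave open whether large smooth data give global solutions; see also \cite[Section 6.1]{KS}. For $b=0$ the conserved energy $\int|s_{x_1}|^2-|s_{x_2}|^2$ has no sign, and the explicit examples in \cite[Appendix C]{BW} do not decay at infinity. Elliptic Schr\"odinger maps can blow up by concentrating a harmonic map \cite{MRR,Pe}, but harmonic maps are not stationary for this equation.

We show that global regularity fails for $b=0$. For $Q\in\mathbb S^2$, let $H^\infty_Q$ be the set of maps $f:\R^2\to\mathbb S^2$ with $f-Q\in H^\sigma$ for all $\sigma$.

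\begin{theorem}\label{t1}
Let $b=0$, $Q\in\mathbb S^2$ and $\varepsilon_0>0$. There are $T\in(0,\varepsilon_0)$ and a solution $s\in C([0,T):H^\infty_Q)$ of \eqref{Ish}, with $s_0-Q$ in the Schwartz class, which has the following properties.

(a) As $t\to T$, we have $\|\nabla s(t)\|_{L^2}=(T-t)^{-1/2+o(1)}$.

(b) For all $t<T$, we have $\|s(t)-Q\|_{C^{1/20}(\R^2)}\le\varepsilon_0$.

(c) Let $\Sigma=\{x_1+x_2=0,\ |x_1|\le1\}$. The Dirichlet energy tends to infinity on each open set that meets $\Sigma$. All derivatives of $s$ stay bounded on each compact set disjoint from $\Sigma$.
\end{theorem}

Stereographic projection and the null coordinates $x=(x_1+x_2)/2$, $y=(x_1-x_2)/2$ turn the equation into
\begin{equation}\label{eq}
E(u):=iu_t+u_{xy}-\frac{2\mu\bar u}{1+\mu|u|^2}\,u_xu_y=0
\end{equation}
with $\mu=1$. The sign $\mu=-1$ describes maps into the hyperbolic plane. Theorem \ref{t1} therefore follows from the next statement.

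\begin{theorem}\label{t2}
Let $\mu=\pm1$ and $\varepsilon_0>0$. There are $T\in(0,\varepsilon_0)$ and a solution $u\in C([0,T):H^\infty)$ of \eqref{eq} with Schwartz initial data, such that (a), (b), (c) hold with $u$ in place of $s-Q$ and $\Sigma=\{x=0,\ |y|\le1\}$.
\end{theorem}

\begin{remark}
After rescaling, the data are as small as we like in $H^\sigma$ for any given $\sigma<1$, and they remain small in $L^\infty$. So for $b=0$ the hypothesis of \cite{ZZ} cannot be removed, or replaced by smallness in these norms. By (b), no bubble forms. We make no claim for $b\ne0$: the proof uses the locality of \eqref{eq} and its invariance under $(x,y)\mapsto(\beta x,y/\beta)$.
\end{remark}

Here is the idea of the proof. A wave packet of frequency $(\xi,\eta)$ travels with velocity $(\eta,\xi)$. Our solution consists of infinitely many generations of packets, supported in thin slabs parallel to the $y$-axis. One generation produces the next in two steps. First, two slabs collide and amplify an exponentially small incoming wave with much larger $\eta$. We call such an incoming wave a \emph{seed}. The amplified wave then crosses a third slab, and these two amplify a second seed, with much larger $\xi$, to a prescribed profile. This happens at two sites. The two outputs meet at $x=0$, where they form a smaller copy of the whole configuration.

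The idea of a self-replicating machine is taken from Tao \cite T, and the use of resonant quartets to reach high frequencies from \cite{CKSTT}. Cascades in which each layer amplifies the next were developed for fluids by C\'ordoba and Mart\'inez-Zoroa \cite{CM}. They have led to blow-up for the unforced Euler equations in work of OpenAI and of Alp\"oge, Buckmaster and Coiculescu \cite{ABC}; see also Palasek \cite{Pa} for a dyadic model. Our first amplifier is the backward-wave oscillator of nonlinear optics \cite{Har}. We use multiphase expansions as in \cite{JMR}, and we pass to an exact solution backward in time, as in Merle \cite M.

Several difficulties are specific to \eqref{eq}. Firstly, the slabs have many instabilities besides the two that we use. The approximate solution must therefore be exponentially accurate, and we construct it in Gevrey spaces. Secondly, resonances of high order cannot be controlled when many generations overlap. Each generation is therefore sent into a region where all earlier ones vanish. Thirdly, the slabs acquire large nonlinear phases, so errors in their profiles cannot be allowed to accumulate. We prescribe the output of the second amplifier and solve for its seed. Finally, the seeds come from spatial infinity and have to cross the remains of earlier generations.

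Section 2 fixes the scales and the function spaces. Section 3 contains the choice of frequencies and the energy estimates. The two amplifiers are analysed in Section 4 and combined in Section 5. In Section 6 we build the approximate solution, and in Section 7 we prove Theorem \ref{t2}.

\section{Notations and main function spaces}

The construction depends on large integers $\kappa,B,A,n_0$, fixed in this order. Constants $c,C$ are absolute, $C_\kappa$ may depend on $\kappa$, and $C_A$ may depend on $\kappa,B,A$. None of them depends on $n$ or $n_0$. After Lemma \ref{res}, $\kappa$ is an absolute constant.

Define
\begin{gather*}
\lambda_n=n^{16},\quad \hat\eta_n=\lambda_1\cdots\lambda_{n-1},\quad\hat\xi_n=\hat\eta_n^{\,9},\quad
\epsilon_n=n^{-A},\quad h_n=(\epsilon_n\hat\eta_n)^{-1},\\
\alpha_n=(h_n/2)^{1/2},\quad L_n=(h_n\hat\xi_n)^{-1},\quad T_n=\epsilon_n/\hat\xi_n,\quad D_n=\lambda_n^{3/2},\quad J_n=n^{2B}.
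\end{gather*}
We often omit the index $n$. For $n\ge n_0$ we have $h\le e^{-n}$, $\hat\xi_n\le e^{Cn\log n}$, and
$$\alpha_{n+1}/\alpha_n\sim\lambda^{-1/2},\qquad L_{n+1}/L_n\sim\lambda^{-8},\qquad T_{n+1}/T_n\sim\lambda^{-9}.$$
A quantity is \emph{negligible} if it is $O(e^{-cJ_n})$. Factors $\hat\xi_n^{\,C_A}$ do not affect this property. We place the blow-up at time $0$ and set
$$t_n=-\sum_{m\ge n}D_mT_m,\qquad t_n^-=t_n-D_nT_n,\qquad I_n=[t_n^-,t_{n+1}^-].$$
\emph{Frame $n$} means the variables $((t-t_n)/T_n,x/L_n,y)$, again written $(t,x,y)$. In this frame the frequencies $\xi,\eta,\omega$ are divided by $\hat\xi_n,\hat\eta_n,\hat\xi_n\hat\eta_n$.

Let $\Lambda$ be the free abelian group with basis $P_{n,k},S_{n,k}$, where $n\ge n_0-1$ is the generation and $k=1,2$. For $K\in\Lambda$, $|K|$ is the $\ell^1$ norm of its coordinates, and its \emph{charge} is their sum. The \emph{carriers} are the basis elements together with
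\begin{equation}\label{quart}
S^*_{n,k}=P_{n,1}+P_{n,2}-S_{n,k},\qquad P^*_{n+1,k}=P_{n,k}+S_{n,k}-P_{n+1,k}.
\end{equation}
Lemma \ref{freq} will give each basis element a frequency $(\xi,\eta)$. We put $\omega=\xi\eta$ on the basis, extend $\xi,\eta,\omega$ additively to $\Lambda$, and write
$$\Theta_K=\xi_Kx+\eta_Ky-\omega_Kt,\qquad \Delta_K=\omega_K-\xi_K\eta_K .$$
The phase $\Theta_K$ is always computed in the original variables.

In frame $n$ we write $P_k=P_{n,k}$, $S_k=S_{n,k}$, $N_k=P_{n+1,k}$, and similarly with stars. Let
$$v_1=2,\qquad v_2=-1,\qquad V_k=(2\lambda-1)v_k-\tfrac12 .$$
These twelve carriers have the \emph{nominal frequencies}
\begin{equation}\label{nom}
\begin{aligned}
P_k&:(1,v_k),&S_k&:(1,\tfrac12+V_k),&N_k&:(\lambda^9,\lambda v_k),\\
P_k^*&:(2\lambda_{n-1}^{-9}-1,v_k),\quad&S_k^*&:(1,\tfrac12-V_k),\quad&N_k^*&:(2-\lambda^9,\lambda v_k).
\end{aligned}
\end{equation}

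Families $Z=(Z_K)_{K\in\Lambda}$ of functions are multiplied by convolution in $K$, and $(\bar Z)_K=\overline{Z_{-K}}$. In frame $n$, a family supported on charge one represents $z=\alpha\sum Z_Ke^{i\Theta_K}$. Then $E(z)=\alpha T_n^{-1}\sum\cE(Z)_Ke^{i\Theta_K}$, where
\begin{equation}\label{lift}
\begin{split}
\cE(Z)_K={}&h^{-1}\Delta_KZ_K+i(\partial_t+\eta_K\partial_x+\epsilon\xi_K\partial_y)Z_K\\
&+\epsilon h\,\partial_x\partial_yZ_K-\mu\Big(\frac{\bar Z\,\mathcal D_1Z\,\mathcal D_2Z}{1+\mu hZ\bar Z/2}\Big)_K .
\end{split}
\end{equation}
Here $(\mathcal D_1Z)_K=(i\xi_K+h\partial_x)Z_K$ and $(\mathcal D_2Z)_K=(i\eta_K+\epsilon h\partial_y)Z_K$.

For a weight $w\ge0$, let $\|f\|_w$ be the least $M$ with $|f|\le Mw$. Given $0<\theta_0,\theta_1\le1$ and $\rho\in[1,2]$, define
$$\|f\|_{(\rho),w}=\sum_{\beta}\frac{\rho^{|\beta|}\theta_0^{\beta_0}\theta_1^{\beta_1+\beta_2}}{|\beta|!^2}\,\|\partial_t^{\beta_0}\partial_x^{\beta_1}\partial_y^{\beta_2}f\|_w .$$
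Suppose that each carrier $j$ has a weight $0\le w_j\le1$. The set $\{w_j>0\}$ is its \emph{tube}. At a point $p$ put
$$W_K(p)=\sup\big\{r\in(0,1]:K\in\operatorname{span}_{\mathbb Z}\{j:w_j(p)\ge r\}\big\},\qquad\sup\emptyset=0,$$
and let
$$\|Z\|_{(\rho)}=\sum_Ke^{\rho|K|}\|Z_K\|_{(\rho),W_K}.$$
This is an algebra norm, by Leibniz' rule and $W_KW_{K'}\le W_{K+K'}$. We call the weights \emph{closed} if $W_j\le C_\kappa w_j$ for every carrier $j$. When no weights are specified, they equal one.

Let $\rho'=\rho-(4n^2J)^{-1}$. We use three elementary facts. First, $(m+1)^2r^m\le2(1-r)^{-2}$ for $0<r<1$. Hence, as operators from radius $\rho$ to radius $\rho'$,
\begin{equation}\label{loss}
\theta_0\partial_t,\quad\theta_1\partial_x,\quad\theta_1\partial_y\quad\text{and multiplication by }|K|\quad\text{have norm at most }J^3 .
\end{equation}
Second, if $\|Z\|_{(\rho)}\le n^{C_A}$, then the components with $|K|>J^2$ are negligible at radius $\rho-n^{-2}/2$. Third, let $X=\partial_t+v\cdot\nabla$ with $\theta_0|v|\le\theta_1/4$, and let $X^{-1}$ be integration along characteristics from one end of a time interval $I$. Then
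\begin{equation}\label{int}
\|X^{-1}f\|_{(\rho)}\le C(|I|+\theta_0)\|f\|_{(\rho)} .
\end{equation}
Indeed, spatial derivatives commute with $X^{-1}$, and time derivatives are read off from the equation. All cutoff functions below are rescalings of fixed functions of Gevrey order $2$.

\section{Preliminary lemmas}

\begin{lemma}[Choice of frequencies]\label{freq}
The frequencies can be chosen so that the following holds in every frame $n\ge n_0$. The twelve carriers are within $C\lambda^9\epsilon$ of \eqref{nom}, and $\Delta_j=0$ for all carriers $j$. If $K$ has charge one, is not a carrier, involves only generations $n-A-1,\dots,n+1$ and no $S_{n+1,k}$, and satisfies $|K|\le J^2$, then
\begin{equation}\label{dio}
|\Delta_K|\ge n^{-C_A}.
\end{equation}
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{freq}}]
After choosing $P_{n_0-1,k}$, we add basis elements in the order $S_{n,1},S_{n,2},P_{n+1,1},P_{n+1,2}$. Each has two parents $K',K''$, namely the two positive terms in \eqref{quart}. If the parents have frequencies $c\pm d$, we give the new element the frequency $c+(\sigma d_1,d_2/\sigma)$, where $\sigma\ne0$. Then $\Delta=0$ for its starred partner. We maintain, in frame $n$,
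$$\xi_{P_k}-1\in[(2k-2)\epsilon,(2k-1)\epsilon],\quad|\eta_{P_k}-v_k|\le\epsilon,\quad|\eta_{S_k}-\tfrac12-V_k|\le\epsilon .$$
These conditions give $|d_1|\sim\epsilon$ for both kinds of parents. The first and third confine each $\sigma$ to an interval of length at least $n^{-C_A}$, on which $|\sigma|^{\pm1}\le n^{C_A}$. The second is then inherited by the next generation.

For $K$ of charge one, $\Delta_K$ is invariant under a common translation of the frequencies, and it is linear in each of $\xi$ and $\eta$. Let $m$ be the first generation involved, and normalize the frequencies of $P_{m,1},P_{m,2}$ to $\pm(1,1)$. Up to a factor at least $n^{-C_A}$, $\Delta_K$ becomes a Laurent polynomial in at most $R=4(A+2)$ consecutive parameters $\sigma$. Its degree and denominators are at most $C_A$, and its coefficients are at most $C_A|K|^2$.

Regard the parameters as indeterminates. We claim that an element is determined by its charge and frequency, and that $\Delta_K\equiv0$ only for carriers. For the first two elements this is clear, since $\Delta_K=4l(1-l)$ when $K=lP_{m,1}+(1-l)P_{m,2}$. Add a new element $j$ with parameter $\sigma$. The first claim persists, because the coefficient of $\sigma$ in $\xi_K$ determines the $j$-coordinate $l$ of $K$. Write $K=lj+K_0$ with $l\ne0$, and suppose $\Delta_K\equiv0$. The coefficients of $\sigma^{\pm1}$ force $K_0$ to have frequency $(1-l)c$. By the first claim, $2K_0=(1-l)(K'+K'')$. This gives $\Delta_K=(1-l^2)d_1d_2$. So $l=\pm1$, and $K$ is $j$ or its partner.

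Finally, number the parameters $\sigma_i$, with $4n<i\le4n+4$ at stage $n$, and fix a large $H=H(A)$. We require, for $r\le R$, that every nonzero integer polynomial in $\sigma_{i-r+1},\dots,\sigma_i$ of degree at most $H$ and height at most $(i-r)^H$ has modulus at least $i^{-C_{A,r}}$. There are at most $i^{C_A}$ such polynomials. Their leading coefficients in $\sigma_i$ are bounded below by induction. It suffices to choose $\sigma_i$ in its interval at distance at least $i^{-C_A}$ from all their roots. This proves \eqref{dio}.
\end{proof}

\begin{lemma}[Finite iteration]\label{iter}
Suppose that for $\rho_0-n^{-2}/2\le\rho\le\rho_0$, a map $\Phi$ sends $\{\|v\|_{(\rho)}\le R\}$ into $\{\|v\|_{(\rho')}\le R\}$ with Lipschitz constant $1/3$. Then $v=\Phi^J(0)$ satisfies $\|v\|\le R$ and $\|v-\Phi(v)\|\le3^{-J}R$ at radius $\rho_0-n^{-2}/2$.
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{iter}}]
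Each step divides the difference of successive iterates by three, and $J+1$ steps lower the radius by at most $n^{-2}/2$.
\end{proof}

Let $\mathbf D=\partial-2\mu\bar u(1+\mu|u|^2)^{-1}\partial u$ be the covariant derivative along $u$. Put $e_m(u)=\|\mathbf D^m\nabla u\|_{L^2}$, with lengths measured in the target metric. Suppose $|u|\le1/2$ and $m\ge2$. By Sobolev's inequality and induction, $\|u\|_{H^{m+1}}$ and $\|u\|_{L^2}+\sum_{j\le m}e_j(u)$ are bounded by polynomials in each other.

\begin{lemma}[Energy estimates]\label{energy}
Let $u$ be an $H^\infty$ solution of \eqref{eq}, and let $z$ be continuous and piecewise $C^1$ with values in $H^\infty$. Assume $|u|,|z|\le1/2$. There is $d(t)\sim\|u-z\|_{L^2}$ such that
\begin{align}
|e_m(u)'|&\le C_m\|\nabla u\|_{L^\infty}^2e_m(u),\label{e1}\\
|d'|&\le C(\|\nabla u\|_{L^\infty}^2+\|\nabla z\|_{L^\infty}^2)\,d+C\|E(z)\|_{L^2}.\label{e2}
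\end{align}
Data in $H^\infty$ of modulus less than $1/4$ have a unique local solution. It continues in either time direction as long as $|u|\le1/4$ and $\nabla u$ is bounded.
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{energy}}]
The equation reads $u_t=i\mathbf D_xu_y$, and the curvature of the target is parallel. So $\Psi=\mathbf D^m\nabla u$ satisfies
$$\mathbf D_t\Psi=\tfrac i2(\mathbf D_x\mathbf D_y+\mathbf D_y\mathbf D_x)\Psi+\sum_{j_1+j_2+j_3=m}\mathbf D^{j_1}\nabla u*\mathbf D^{j_2}\nabla u*\mathbf D^{j_3}\nabla u .$$
The first operator on the right is skew-adjoint. Now \eqref{e1} follows from the interpolation inequality of \cite[Section 12]{Ham},
$$\|\mathbf D^j\nabla u\|_{L^{2m/j}}\le C_m\|\nabla u\|_{L^\infty}^{1-j/m}e_m(u)^{j/m}.$$

For \eqref{e2}, realize the target in $\{\langle s,s\rangle=\mu\}\subset\R^3$, where $\langle s,s\rangle=s_1^2+s_2^2+\mu s_3^2$. Let $s,\tilde s$ correspond to $u,z$. Set $f=s-\tilde s$, $g=(s+\tilde s)/2$ and $d^2=\int\langle f,f\rangle$. Up to $O(d\|E(z)\|_{L^2})$ and a sign, $(d^2)'$ equals
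$$2\int\det(f,g,f_{xy})=-\int\big(\det(f,g_x,f_y)+\det(f,g_y,f_x)\big).$$
We have $|\langle g,g\rangle|\sim1$ and
$$\langle f,g\rangle=0,\qquad\langle\partial f,g\rangle=-\langle f,\partial g\rangle,\qquad\langle\partial g,g\rangle=-\tfrac14\langle f,\partial f\rangle .$$
Expanding along the $g$-components, we see that both determinants are $O(|f|^2(|\nabla s|+|\nabla\tilde s|)^2)$. This gives \eqref{e2}, and with it uniqueness.

For existence, add $\nu(\mathbf D_xu_x+\mathbf D_yu_y)$ to the equation, as in \cite{DW}. The upper bound in \eqref{e1} holds uniformly as $\nu\downarrow0$, so the parabolic solutions converge on a common interval. The symmetry $u\mapsto\bar u(-t)$ reverses time.
\end{proof}

\section{Linear estimates}

This section treats the two amplifiers. Let $3/8\le\lambda\nu\le1$, and put
$$\ell(t)=\tfrac\pi4+\nu(\kappa^2\sqrt\lambda-t),\qquad t_s=-\lambda^{2/3},$$
$$\cZ=\{(t,\zeta):\ |\zeta+\ell(t_s)|\le t-t_s,\ \ -\ell(t)-1\le\zeta\le\ell(t)\}.$$
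On this convex set $t\le4\lambda$ and $|\zeta|\le2$. For $U=(U_+,U_-)$, let $\cK_\gamma U$ be the solution $\tilde U$ on $\cZ$ of
$$(\partial_t+\partial_\zeta)\tilde U_+=\gamma U_-,\qquad(\partial_t-\partial_\zeta)\tilde U_-=\bar\gamma U_+$$
with zero inflow. This is a Volterra operator. We write $\cK$ when $\gamma=1_{|\zeta|\le\ell}$.

Let $\tilde\ell=\max(\ell,2/3)$, and let $\varphi(t)\in(0,\pi)$ solve $\varphi=2\tilde\ell\sin\varphi$. Define
$$\Gamma=-\cos\varphi,\qquad w_0(t)=\exp\int_0^t\Gamma .$$
The function $\Gamma$ increases with $\tilde\ell$ and vanishes at $\tilde\ell=\pi/4$. So, with matching signs,
\begin{equation}\label{Gam}
\Gamma(t)\sim(\kappa^2\sqrt\lambda-t)/\lambda\qquad\text{for }t_s-2\le t\le20\lambda .
\end{equation}
Let $\chi_s\ge0$ be a translate of a fixed nonzero bump, supported in $[\tau_s,\tau_s+1]$, where $\tau_s=t_s+\ell(t_s)$. Put
$$U^s=\big(w_0(t_s)\chi_s(t-\zeta),0\big),\qquad U^0=(1-\cK)^{-1}U^s .$$

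\begin{lemma}[First amplifier]\label{amp1}
Assume $|\gamma|\le1_{|\zeta|\le\ell}+\lambda^{-5/4}$. There are absolute constants $c_0,C_0$ for which the following holds.

(a) Let $\phi(t)$ be Lipschitz and nondecreasing, with $C_0/\lambda\le\phi\le c_0$. Put $w_\phi=w_0\exp\int_{t_s}^t\phi$. If $|f|\le\phi w_\phi$, then $|(1-\cK_\gamma)^{-1}f|\le Cw_\phi$.

(b) We have $|(1-\cK_\gamma)^{-1}U^s|\le Cw_0$. Moreover $U^0_+(t,\ell(t))\ge cw_0(t)$ for $|t|\le\sqrt\lambda$.
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{amp1}}]
On $\{|\zeta|\le\tilde\ell\}$, the operator $(\mathcal LU)_\pm=(\partial_t\pm\partial_\zeta)U_\pm-U_\mp$ obeys a comparison principle. Let $r_\pm=\tilde\ell\pm\zeta$ and $E_\pm=\sin(r_\pm\sin\varphi)$. Then $E_\pm\sim r_\pm$ and $(\Gamma\pm\partial_\zeta)E_\pm=E_\mp$. Fix a smooth $p$ with $0\le p(r)\le r$, $p(r)=r$ near $0$, and $p(r)=0$ for $r\ge1$. For $U^\phi_\pm=w_\phi(E_\pm+c_1\phi\,p(r_\pm))$ we compute
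$$(\mathcal LU^\phi)_\pm=w_\phi\big[\phi(E_\pm+c_1H_\pm)+c_1(\phi'+\phi^2)p(r_\pm)+O(\lambda^{-1})\big],$$
where $H_\pm=p'(r_\pm)+\Gamma p(r_\pm)-p(r_\mp)$. Near $r_\pm=0$ we have $H_\pm\ge1/2$. Hence $E_\pm+c_1H_\pm\ge c$ if $c_1$ is small. It follows that $\mathcal LU^\phi\ge c\phi w_\phi$ in case (a), and that $\mathcal LU^\phi\le0$ for $\phi=-C_0/\lambda$.

The function $(1-\cK)^{-1}f-f$ has zero inflow and source bounded by $|f|$. Comparison gives (a) for $\cK$. Values outside $|\zeta|\le\ell$ are obtained by transport over a bounded time. Since $\cK_{\lambda^{-5/4}}w_\phi\le C\lambda^{-1/4}\phi w_\phi$, a Neumann series gives (a) for $\cK_\gamma$.

At time $t_s+10$ we have $U^0_\pm\sim w_0(t_s)r_\pm$. The upper bound holds because $U^0$ is bounded by $Cw_0(t_s)$ and has zero inflow by then. The lower bound follows by keeping finitely many terms of the positive series $\sum\cK^jU^s$. Comparison with $U^\phi$ for $\phi=\pm C_0/\lambda$ proves (b) for $\cK$. The case of $\cK_\gamma$ follows from (a) with $\phi=C_0/\lambda$.
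\end{proof}

For the second amplifier put
$$D_1=\lambda^{3/4},\quad G=\lambda^{1/4},\quad I^0=[D_1,D_1+G],\quad w_N(t)=\exp\big(-\sqrt\kappa\,|I^0\cap[t,\infty)|\big).$$
Let $\gamma^0$ be a bounded function which vanishes outside $I^0$ and satisfies $\gamma^0\ge2\sqrt\kappa$ on $I^0$. Denote by $[f]$ the infimum of $M+\int e\,dt$ over all bounds $|f|\le M\gamma^0+e$ with $M,e\ge0$.

\begin{lemma}[Second amplifier]\label{amp2}
Let $I^0\subset[t',t'']$, and let $[\gamma-\gamma^0]$ be less than a small absolute constant. Then the problem
$$p'=\gamma q+f_1,\qquad q'=\bar\gamma p+f_2,\qquad q(t')=0,\qquad p(t'')=F$$
has a unique solution, and $|p|+|q|\le C(|F|+[f/w_N])\,w_N$.
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{amp2}}]
By a Neumann series we may assume $\gamma=\gamma^0$. The functions $u_\pm=p\pm q$ satisfy $u_\pm'=\pm\gamma^0u_\pm+f_1\pm f_2$, with
$$u_+(t'')=2F-u_-(t''),\qquad u_-(t')=u_+(t').$$
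Integrate $u_+$ backward and $u_-$ forward. Both integrations obey the stated bound, since $0\le w_N'/w_N\le\gamma^0/2$. The boundary conditions are coupled only through the small factor $\exp(-2\int\gamma^0)$.
\end{proof}

\section{Estimates for the resonant system}

We work in frame $n$, with the nominal frequencies \eqref{nom}. The time interval is $[-D,t_*]$, where $t_*$ corresponds to the blow-up time. Let $t_H$ correspond to $t^-_{n+1}$. Both $t_*$ and $t_H$ equal $D+O(\lambda^{-7})$. Put $X_j=\partial_t+\eta_j\partial_x$. The lines and rays of a carrier $j$ are integral curves of $X_j$.

There are two sites, $k=1,2$. At site $k$ we use the coordinates
$$\vartheta=\frac{x-\lambda v_k(t-D)}{(\lambda-1)v_k},\qquad\zeta=\frac{x-x_k-t/2}{V_k},\qquad\tau=t-\zeta .$$
The constant $x_k=-\lambda v_kD+O(\lambda^{7/4})$ is chosen so that $\tau=0$ at $(t,\vartheta)=(D_1,0)$. Then $t-\vartheta-D_1=(2+O(\lambda^{-1}))\tau$.

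In $(t,\zeta)$, the carriers $S_k,S_k^*,P_k,P_{3-k}$ have speeds $1,-1,\nu,-\nu$, where $\nu=3/(2|V_k|)$. In $(t,\vartheta)$, the carriers $S_k,P_k,N_k,N_k^*$ have speeds $1,-1,0,0$. Site $k$ has three \emph{slabs},
\begin{gather*}
\cB_k=\{0\le\ell+\zeta\le4\},\qquad\cB_k'=\{0\le\ell-\zeta\le4\},\\
\cB_k''=\{D_1\le t+\vartheta\le D_1+G\}.
\end{gather*}
They move in $x$ with velocities $v_k,v_{3-k},v_k$. The site also has two \emph{zones}: the set $\cZ_k=\cZ$ of Section 4, and
$$\cZ_k'=\{|\vartheta|\le\lambda^{-6},\ D_1\le t+\vartheta\le D_1+30\lambda\}.$$

Let $\chi_n(y)$ be a cutoff supported in $|y|\le1+1/n$ and equal to one for $|y|\le1+1/(n+1)$. For each slab take a cutoff in its defining variable, supported in the slab and equal to one except within $\lambda^{-2}$ of the ends. Multiply it by $\chi_n(y)e^{i\upsilon(x-vt)}$, where $v$ is the velocity of the slab. The real constants $\upsilon$ are chosen below. Let $F_k$ be the sum of these functions over the three slabs of velocity $v_k$. Let $F_k^+$ be the corresponding function for generation $n+1$, written in frame $n$ and multiplied by $\alpha_{n+1}/\alpha_n$. It is constant along $N_k$-lines, is supported in $|\vartheta|\le\lambda^{-6}$, and satisfies $|F_k^+|\le2\lambda^{-1/2}$.

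Set
\begin{equation}\label{rho}
\delta=\frac\kappa\lambda,\qquad\varrho(t)=\lambda\delta^2\int_{t_s-1}^tw_0^2,\qquad\phi=C_1(\lambda^{-1}+\varrho),\qquad w=w_\phi ,
\end{equation}
where $C_1$ is a large absolute constant. By \eqref{Gam}, on $[t_s-1,20\lambda]$ we have
\begin{equation}\label{wb}
\varrho\le C_\kappa\lambda^{-1/2},\qquad\int_{t_s}^{2G}\varrho\le C\kappa^{-2},\qquad w(t)\le C_\kappa e^{-ct^2/\lambda}.
\end{equation}

We now define the tubes and weights. All of them are restricted to $y\in\operatorname{supp}\chi_n$, and weights are truncated at $1$.
\begin{itemize}
\item $P_k^*$ has weight $1$ on the three slabs of velocity $v_k$.
\item $P_k$ has weight $1$ on these slabs and on its forward rays from $\cZ_k$. On its remaining forward rays from $\cZ_k'$, the weight is the value of $w(\tau)$ where the line meets $\vartheta=0$.
\item $S_k$ has weight $w(\tau)$ on the seed lines $\tau_s\le\tau\le\tau_s+1$, on its forward rays from $\cZ_k$ and from $\cZ_k'\cap\{\tau\le11\lambda\}$, and on its backward rays from $\cZ_k'\cap\{\tau\ge10\lambda\}$.
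\item $S_k^*$ has weight $w(t+\zeta)$ on its forward rays from $\cZ_k$.
\item $N_k$ has weight $w_N(t)$ on $\operatorname{supp}F_k^+$. So does $N_k^*$, on the part where $t+\vartheta\ge D_1$.
\end{itemize}
All other carriers have weight zero.

\begin{lemma}\label{closed}
These weights are closed. Among carriers whose tubes have a common point, the only linear relations are $P_1+P_2=S_k+S_k^*$ in $\cZ_k$ and $P_k+S_k=N_k+N_k^*$ in $\cZ_k'$.
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{closed}}]
The only carrier with equal nonzero coordinates on $P_{n-1,k}$ and $S_{n-1,k}$ is $P_k^*$. So $P_1^*$ and $P_2^*$ can be ignored.

In $\cZ_k$ only $P_1,P_2,S_k,S_k^*$ occur. The first two have weight one, and the last two have comparable weights. In $\cZ_k'$ only $P_k,S_k,N_k,N_k^*$ occur. The last two have equal weights. The first two have comparable weights, which are bounded below wherever $w_N<1$. So the weights are closed in the zones.

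We claim that at every other point the carriers present are at most two in number, or belong to one of the sets
\begin{equation}\label{sets}
\{P_1,P_2,N_k\},\qquad\{N_k,N_k^*,S_{3-k}\},\qquad\{N_1,N_1^*,N_2,N_2^*\}.
\end{equation}
The coordinates in \eqref{quart} show that each such set is independent and spans no further carrier. So the claim implies the lemma.

Measure $t$ in units of $D$ and $x$ in units of $\lambda D$. As $\lambda\to\infty$, the tubes shrink to the following segments in $|t|\le1$:
\begin{align*}
&x=-v_k\ \ (\text{slabs of site }k),&&x=v_k(2t-1)\ \ (S_k),\\
&x=-v_k(2t+1),\ t\ge0\ \ (S_k^*),&&x=v_k(t-1)\ \ (N_k,N_k^*).
\end{align*}
Away from the points $(0,-v_k)$, these meet only in pairs, at times $\frac12,\frac35,\frac34,\frac34,1$. When $S_1$ crosses site $2$, the tubes of $P_1$ and $P_2$ there are disjoint. This proves the claim away from $(0,-v_k)$.

Near $(0,-v_k)$, consider first $P_1,P_2,S_k,S_k^*$. Inside the cone $|\zeta+\ell(t_s)|\le t-t_s$, the carriers $P_{3-k},S_k^*$ lie in $\zeta\le\ell$. The carriers $P_k,S_k$ lie in $\zeta\ge-\ell-1$, apart from the backward rays of $S_k$. So three of the four can meet there only in $\cZ_k$ or on those rays. The backward rays cross $\cB_k,\cB_k'$ after $P_1,P_2$ have separated, and they meet $S_k^*$ only in $\zeta\le-2\lambda$. Outside the cone $S_k^*$ is absent, and the seed lines miss $P_k$.

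Next, $N_k$ passes $\cB_k,\cB_k'$ at time $-D_1+O(1)$, long before $S_k$ arrives. It then meets $P_k$ only in $\cZ_k'$. Before $\cZ_k'$ the carrier $N_k^*$ is absent, and after $\cZ_k'$ the strip $|\vartheta|\le\lambda^{-6}$ contains neither $P_k$ nor $S_k$. This proves the claim.
\end{proof}

Let $[j,l]=\xi_j\eta_l+\xi_l\eta_j$. Both pairs in a relation of Lemma \ref{closed} have the same bracket, namely $1$ in the first relation and $2\lambda v_k$ in the second. With $Z_j=e^{i\psi_j}a_j$ and $\psi_j$ real, the leading part of \eqref{lift} on the carriers gives the system
\begin{equation}\label{sys}
\begin{split}
X_j\psi_j&=\mu\Omega_j,\qquad\Omega_j=\sum_l[j,l]|a_l|^2-\xi_j\eta_j|a_j|^2,\\
X_ja_j&=i\mu\sum[l,l']\,e^{i(\psi_l+\psi_{l'}-\psi_j-\psi_{j'})}a_la_{l'}\bar a_{j'}+g_j .
\end{split}
\end{equation}
The last sum runs over the relations $l+l'=j+j'$ of Lemma \ref{closed}, and $g_j$ is a forcing term. We multiply $\Omega_{S_k^*}$ by a cutoff equal to $1$ for $\zeta\le5$ and to $0$ for $\zeta\ge6$. This changes nothing on the tube of $S_k^*$.

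The amplitude $a_{P_k^*}$ enters the other equations only through its modulus. In this section we write $|a_{P_k^*}|^2=|F_k|^2+r_k$ and regard $r_k$ as given. Let $\bU$ denote the remaining amplitudes and all the phases. The phases and the $r_k$ have weight one. We impose
\begin{equation}\label{bc}
\begin{aligned}
&a_{P_k}=F_k,\quad a_{S_k^*}=a_{N_k^*}=0,\quad\psi_{N_k}+\psi_{N_k^*}=0&&\text{at }t=-D,\\
&a_{N_k}=F_k^+,\quad\psi_{N_k}=0&&\text{at }t=t_H,
\end{aligned}
\end{equation}
and the other phases vanish at $t=-D$. Along each $S_k$-line we require
\begin{equation}\label{bcS}
\chi(\tau)\,a_{S_k}(-D)+(1-\chi(\tau))\,a_{S_k}(t_*)=\delta w_0(t_s)\chi_s(\tau).
\end{equation}
Here $\chi$ is a cutoff equal to $1$ for $\tau\le10\lambda$ and to $0$ for $\tau\ge11\lambda$. Thus the late lines are integrated backward. Without this device, $P_k$ and $S_k$ would scatter into each other inside the new slabs forever.

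\begin{lemma}\label{res}
Let $\kappa$ be large and $g=r=0$. Then \eqref{sys}--\eqref{bcS} has a smooth solution $\bU^\circ$ with
$$|a_j|\le C_\kappa w_j,\quad|\psi_j|\le\lambda^C,\quad|a_{P_k}-F_k|\le\lambda^{-1},\quad|a_{N_k^*}|\le C\lambda^{-1/2}.$$
All its derivatives have finite weighted norms. The problem linearized at $\bU^\circ$, with homogeneous boundary conditions and forcing in all equations, is uniquely solvable. Its solution operator preserves smoothness and has norm at most $\lambda^C$ in the weighted sup norms.
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{res}}]
Outside the zones the amplitudes are constant along their lines, and the phases are found by integration. Neither site influences the zones of the other. So we fix $k$ and mostly omit it. The variable $y$ is a parameter.

Suppose first that $a^{\rm in}=a_N(-D)$ is given, with $|a^{\rm in}|\le e^{-G}$. A solution satisfies
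\begin{equation}\label{MR}
|a_N|^2-|a_{N^*}|^2=|a^{\rm in}|^2 .
\end{equation}
The pair $N,N^*$ enters $\Omega_{P_k}$, $\Omega_S$ and $\Omega_N+\Omega_{N^*}$ in the form
$$O(\lambda)(|a_N|^2+|a_{N^*}|^2)+O(\lambda^{10})(|a_N|^2-|a_{N^*}|^2).$$
We substitute \eqref{MR} in the second term, and justify this in Step 3. Every contribution of $a^{\rm in}$ to a phase is $O(\lambda^Ce^{-2G})$. Let $\psi_j^0$ be the phases computed with $|a_{P_l}|=|a_{P_l^*}|=|F_l|$ and all other amplitudes zero.

\emph{Step 1: the first zone.} Put $\Psi=\psi_{P_1}+\psi_{P_2}-\psi_S-\psi_{S^*}$. Where $|F_1|=|F_2|=1$, the corresponding function $\Psi^0$ is affine in $(t,\zeta)$, since each edge that a line has crossed contributes a constant. Take $\upsilon=0$ on $\cB_k'$. Choose $\upsilon$ on $\cB_k$ so that in this region $i\mu e^{i\Psi^0}F_1F_2=e^{i\varphi_0(t+\zeta)}$, with $\varphi_0$ affine. Then $U=(a_S,e^{i\varphi_0}\bar a_{S^*})$ must solve
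\begin{equation}\label{U}
U=\delta(1-\cK_\gamma)^{-1}U^s,\qquad\gamma=i\mu e^{i(\Psi-\varphi_0)}a_{P_1}a_{P_2}.
\end{equation}

Let $U$ be given with $|U|\le C\delta w_0$. The equations for $a_{P_1},a_{P_2}$ and the four phases give
\begin{equation}\label{dep}
|a_{P_l}-F_l|\le C\varrho/\lambda,\qquad|\Psi-\Psi^0|\le C(\varrho+\lambda^{-2}).
\end{equation}
To see this, note that the $P$-lines spend time $O(\lambda)$ in $\cZ$, and that $\Omega_{P_l}$ contains the $|a_P|^2$ with coefficients $O(1)$ and the $|U_\pm|^2$ with coefficients $O(\lambda)$. The lines of $S,S^*$ spend time $O(1)$ in the slabs, with coefficients $O(\lambda)$. Before that, $S$ meets $S^*$ with coefficient $1$, and the self-interaction of the seed is exponentially small. A change of $\Psi$ feeds back on $\Psi$ with a factor $C\varrho\ll1$, so these equations are solved by contraction.

By \eqref{dep} and \eqref{wb}, Lemma \ref{amp1} applies to $\gamma$. So the right side of \eqref{U} is again bounded by $C\delta w_0$. Now change $U$ by at most $M\delta w$. Since $w/w_0$ increases, the same computation shows that $\gamma$ changes by at most $CM(\varrho+\lambda^{-2})w/w_0$. By Lemma \ref{amp1}(a) and \eqref{rho}, the right side of \eqref{U} changes by at most $(C/C_1)M\delta w$. Thus \eqref{U} is solved by contraction.

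Where $\chi_n=1$, \eqref{dep} and the thinness of the edges give
$$|(\cK_\gamma-\cK)U|\le C(\varrho+\lambda^{-2})\delta w_0 .$$
Apply Lemma \ref{amp1}(a) with $C_0/\lambda+\kappa^2\varrho$ in place of $\phi$. By \eqref{wb}, we get $|U-\delta U^0|\le C\kappa^{-2}\delta w_0$ for $t\le2G$. Hence the outgoing amplitude satisfies
\begin{equation}\label{out}
a_S=\delta\,U^{\rm out}(\tau)\,(1+O(\kappa^{-2})),\qquad c\le U^{\rm out}\le C,\qquad-1\le\tau\le G .
\end{equation}

\emph{Step 2: the second zone.} Put $P=P_k$ and $\Psi=\psi_P+\psi_S-\psi_N-\psi_{N^*}$. In the variables $(t,\vartheta)$,
\begin{equation}\label{pair}
\partial_ta_N=\gamma\,\bar a_{N^*},\qquad\partial_ta_{N^*}=\gamma\,\bar a_N,\qquad\gamma=2i\mu\lambda v_ke^{i\Psi}a_Pa_S .
\end{equation}
Only points with $\chi_n=1$ matter. The function $\Psi^0$ is affine where $|F_k|=1$. Choose $\upsilon$ on $\cB_k''$ so that $e^{i\Psi^0}F_k$ is independent of $t$ there. Since $|\vartheta|\le\lambda^{-6}$, this factor is then constant up to $o(1)$.

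Let $a_N,a_{N^*}$ be given in $\cZ'$, bounded by $C\lambda^{-1/2}w_N$. They couple $a_P$ and $a_S$ with a bounded coefficient, and the lines of $P,S$ cross $\cZ'$ in time $2\lambda^{-6}$. The phase $\Psi$ depends on $a_P,a_S$ with Lipschitz constant $C_\kappa\lambda^2$. So $a_P,a_S$ are found by contraction. They differ from the values supplied by Step 1 by at most $C_\kappa\lambda^{-6}$ times their weights.

Consider $\Psi-\Psi^0$ for $t\in I^0$. The first zone and the crossing of $S$ by other lines contribute $O(\max\varrho)$. The self-interaction of $S$ between the zones contributes $O(\lambda\delta^2D_1)=o(1)$. The pair contributes $o(1)$ to $\psi_P,\psi_S$, and at most $C\int_{I^0}w_N^2+o(1)\le C\kappa^{-1/2}$ to $\psi_N+\psi_{N^*}$. After $\cB_k''$ we have $|\gamma|\le C_\kappa\lambda^{-5}$. Put $\gamma^0=2|v_k|\kappa\,U^{\rm out}1_{I^0}$. By \eqref{out}, there is a real constant $\varphi_1$ with
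$$[e^{-i\varphi_1}\gamma-\gamma^0]\le C\kappa^{-1/2}.$$
Lemma \ref{amp2}, applied to $(p,q)=(a_N,e^{i\varphi_1}\bar a_{N^*})$, solves \eqref{pair} and \eqref{bc} with the bound $C\lambda^{-1/2}w_N$.

Now change the given pair by at most $M\lambda^{-1/2}w_N$. Then $\Psi$ changes by at most $CM\kappa^{-1/2}$ on $I^0$, and by at most $CM\lambda$ afterwards. The amplitudes $a_P,a_S$ change by at most $C_\kappa M\lambda^{-5}$. So $\gamma$ changes by at most $CM\kappa^{-1/2}$ in the norm $[\,\cdot\,]$. By Lemma \ref{amp2} we have a contraction.

\emph{Step 3: conclusion.} Step 2 returns an incoming value of $a_N$ of size at most $Ce^{-\sqrt\kappa G}\le e^{-G}$. It depends on $a^{\rm in}$ only through $|a^{\rm in}|^2$, with Lipschitz constant $\lambda^C$. A third contraction makes it equal to $a^{\rm in}$. Then \eqref{pair} implies \eqref{MR}, and we have solved the original problem.

All three maps preserve smoothness. Each derivative of the iterates obeys a linear recursion with the same contraction factor, plus terms of lower order. By induction on the order, the solution is smooth and its derivatives have finite weighted norms.

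For the linearized problem, we first remove the forcing in the phase equations by integrating it. This costs a factor $\lambda^C$. Then we linearize Steps 1--3. The right side of \eqref{MR} acquires the known term
\begin{equation}\label{MRg}
2\operatorname{Re}\int_{-D}^t(\bar a_Ng_N-\bar a_{N^*}g_{N^*}).
\end{equation}
Each step becomes a linear contraction with the same factor as before. By Lemmas \ref{amp1}(a) and \ref{amp2}, its inhomogeneous term is at most $\lambda^C$ times the forcing. This proves the last assertion.
\end{proof}

\begin{lemma}[Gevrey estimates]\label{gev}
There are absolute constants $C_2,C_3$ with the following property. Let $\theta_1=\lambda^{-C_2}$ and $\theta_0=\theta_1^2$. The terms with $\beta\ne0$ contribute at most $\lambda^{-1}$ to $\|\bU^\circ\|_{(2)}$. If $\|g\|_{(\rho)}+\|r\|_{(\rho)}\le\lambda^{-C_3}$, then \eqref{sys}--\eqref{bcS} has a solution $\bU(g,r)$, independent of $\rho$, with $\bU(0,0)=\bU^\circ$. It is Lipschitz in $(g,r)$ for the norm $\|\cdot\|_{(\rho)}$, with constant $\lambda^C$.
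\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{gev}}]
Let $M$ be the part of $\|\bU^\circ\|_{(2)}$ with $1\le|\beta|\le m$. It is finite, continuous in $\theta_1$, and tends to zero with $\theta_1$.

A spatial derivative of $\bU^\circ$ solves the linearized system. Each term in its data and forcing contains a derivative of an explicit function, or at least two derivatives of $\bU^\circ$ as factors. We remove the data by subtracting their extensions along lines, cut off to $t\ge D/2$ in the case of $N_k$. While $M\le1$, Lemmas \ref{closed} and \ref{res} bound the contribution of the spatial derivatives by $\lambda^C(\theta_1+M^2)$. Derivatives containing $\partial_t$ are read off from \eqref{sys}, and contribute at most $\lambda^C\theta_0/\theta_1$. Hence $M\le\lambda^C(\theta_1+M^2)$. By continuity, $M\le\lambda^C\theta_1$ for $\theta_1\le\lambda^{-C_2}$, uniformly in $m$.

In the same way, a solution $\dot\bU$ of the linearized problem with forcing $f$ satisfies
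$$\|\dot\bU\|_{(\rho)}\le\lambda^C\|f\|_{(\rho)}+\lambda^C\theta_1\|\dot\bU\|_{(\rho)},$$
first with truncated norms. The last term is absorbed if $C_2$ is large. The nonlinear remainder is quadratic in these algebra norms, so the contraction principle gives $\bU(g,r)$.
\end{proof}

\section{Approximate solutions}

\begin{lemma}[One generation]\label{core}
For each $n\ge n_0$ there is a family $Z^n$ on $[-D,t_*]$, in frame $n$, with components $|K|\le J^2$. In the norm of Lemma \ref{gev} with $\rho=2-n^{-2}$, it has the following properties.

(a) $\cE(Z^n)$ is negligible.

(b) The carrier components are within $\epsilon^{1/5}$ of those given by $\bU^\circ$. The other components have total norm at most $h^{1/2}$.

(c) At time $t^-_{n+1}$, the components $P_{n+1,k}$ and $P^*_{n+1,k}$ of $\alpha_nZ^n$ and $\alpha_{n+1}Z^{n+1}$ coincide.
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{core}}]
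Assume that initial values $F_k^*$ for $P_k^*$ are given. We extend them along their lines, and assume that they are supported in the slabs of velocity $v_k$, with
\begin{equation}\label{ind}
\|F_k^*\|_{(2)}\le\lambda,\qquad\big\||F_k^*|^2-|F_k|^2\big\|_{(2)}\le\epsilon^{1/4}.
\end{equation}
For $n=n_0$ we take $F_k^*=F_k$.

The unknowns are the twelve forcing terms $g_j$ and a family $Z^\sharp$ supported on non-carriers with $|K|\le J^2$. We work in the ball
$$\|g\|_{(\rho)}+h^{-1/2}\|Z^\sharp\|_{(\rho)}\le\epsilon^{1/2}.$$
Set $a_{P_k^*}=F_k^*+X_{P_k}^{-1}g_{P_k^*}$ and apply Lemma \ref{gev}. Let $Z$ consist of the components $e^{i\psi_j}a_j$ and $Z^\sharp$. By \eqref{lift}, \eqref{sys} and Lemma \ref{closed},
$$\cE(Z)_j=ie^{i\psi_j}g_j+\mathcal R_j,\qquad\cE(Z)_K=h^{-1}\Delta_KZ_K^\sharp+\mathcal R_K ,$$
for carriers $j$ and non-carriers $K$ respectively. Each term of $\mathcal R_j$ contains a factor $\epsilon$, $h$ or $Z^\sharp$, or the difference between an actual and a nominal frequency. By \eqref{loss}, the size and the Lipschitz constant of $(\mathcal R_j)$, from $\rho$ to $\rho'$, are at most $\lambda^CJ^6(\epsilon+h^{1/2})$. For $(\mathcal R_K)$ they are at most $\lambda^CJ^6$. Take $A$ large compared with $B$. By \eqref{dio} and $h\le e^{-n}$, Lemma \ref{iter} applies to
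$$(g,Z^\sharp)\mapsto\big(ie^{-i\psi_j}\mathcal R_j,\ -h\Delta_K^{-1}\mathcal R_K1_{|K|\le J^2}\big).$$
The components with $|K|>J^2$ are negligible. This gives (a) and (b).

Define the next initial values $F_k^*$ to be $(\alpha_n/\alpha_{n+1})Z_{N_k^*}(t_H)$. Then (c) holds by \eqref{bc}. By \eqref{MR} and \eqref{MRg}, the function $|a_{N_k}|^2-|a_{N_k^*}|^2$ has norm at most $\lambda^C\epsilon^{1/2}$. Derivatives in $t$ and $x$ become smaller in the new frame, and $2\lambda_{n+1}^{-C_2}\le(2-n^{-2})\lambda_n^{-C_2}$. So \eqref{ind} holds for $n+1$.
\end{proof}

\begin{lemma}[Joining two generations]\label{join}
In frame $n+1$, let $Y$ be the part of $Z^n$ supported in the tubes of $N_1,N_2$. Let $Y'$ be the part of $Z^{n+1}$ supported in its slabs. On an initial time interval of length $n^{-C_A}$, the difference $Y-Y'$ is negligible, together with its derivatives of order at most two.
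\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{join}}]
We use unweighted norms on an interval of length $\theta_0=n^{-C_A}$, with $\theta_1$ as before. Subtract the two equations \eqref{lift}. The carrier components of $Y-Y'$ vanish initially. We solve for their time derivatives and use \eqref{int}, which gains a factor $C\theta_0$. For the other components we solve for the term with $\Delta_K$, which gains a factor $hn^{C_A}$. If $\theta_0$ is small enough, then
$$\|Y-Y'\|_{(\rho')}\le\tfrac13\|Y-Y'\|_{(\rho)}+O(e^{-cJ}).$$
Iterate this $J$ times.
\end{proof}

On this interval we pass from $Y$ to $Y'$ with a cutoff in time. The resulting error is negligible. The rest of $Z^n$ is kept until the blow-up time. For $t\ge9D/10$ in frame $n$ we call it the \emph{debris} of generation $n$. By the proof of Lemma \ref{closed}, it lies in
\begin{equation}\label{deb}
\tfrac12\lambda_nD_nL_n\le|x|\le7\lambda_nD_nL_n
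\end{equation}
in the original variables. The upper bound holds for all of $Z^n$. At each point, the debris involves only $P_k,P_k^*$ for one $k$, or a single carrier.

At time $t_n^-$, the four components $S_k,N_k$ of $Z^n$ are isolated from each other and from the slabs. They are the \emph{seeds} of generation $n$. Their weights are $O(e^{-cn^4})$, so their unweighted norms are at most $e^{-n^3}$. We must continue them backward in time. Their backward rays satisfy, in the original variables,
\begin{equation}\label{cone}
\tfrac12\hat\eta_{n+1}|t|\le|x|\le5\hat\eta_{n+1}|t| .
\end{equation}
These rays miss one another, the slabs of generation $n$, and the seeds of other generations. By \eqref{deb}, they meet the rest of generation $m<n$ only when
$$|t|\le t_{m,n}:=14\lambda_mD_mL_m/\hat\eta_{n+1}.$$
For $|t|\le2t_{m,n}$ it has become debris, and all older seeds have left it. Put $t_n^\flat=-10/\hat\xi_n$. During $[t_n^\flat,t_n^-]$ the seeds stay in $|x|\le50\lambda L_n/\epsilon$, so they meet only generations $m\ge n-A$.

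\begin{lemma}[Crossing the debris]\label{cross}
The seeds of generation $n$ extend to $[t_n^\flat,t_n^-]$, and the debris of generations $n-A\le m<n$ can be modified for $|t|\le t_{m,n}$, so that $\cE$ changes by a negligible amount. The extension and the modification have norm at most $e^{-n^3/2}$ in frame $n$, with $\theta_1=n^{-C_A}$ and $\theta_0=\theta_1^2$.
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{cross}}]
We argue by induction on $n$, starting step $n$ at the radius $1+\sum_{i\ge n}i^{-2}$. Let $Y$ be the debris in question for $|t|\le2t_{m,n}$, including earlier modifications. In frame $n$ its norm is at most $n^{C_A}$.

We now use the actual frequencies. Thus $X_j=\partial_t+\eta_j\partial_x+\epsilon\xi_j\partial_y$, and $\Omega_j=\sum_lc_{jl}|Y_l|^2$ is the expression in \eqref{sys}. The tube of $j$ is the union of the characteristics of $X_j$ through the support of that seed or debris component, and its weight is one. A debris tube grows by at most $\lambda_m^C\epsilon_m$ in frame $m$, and this happens at most $A$ times. So the carriers at a point are those of one piece of debris, and at most one seed. They are independent and span no further carrier. Hence the weights are closed, and \eqref{lift} gives
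$$f_j:=(X_j-i\mu\Omega_j)Y_j=O(n^{C_A}h^{1/2}).$$

Given forcing terms $g_j$, define the carrier components of a correction $H$ by
$$X_lm_l=2\operatorname{Re}(\bar Y_lg_l),\qquad(X_j-i\mu\Omega_j)H_j=i\mu Y_j\sum_lc_{jl}m_l+g_j .$$
For the debris we integrate forward from zero. For a seed we have $Y_j=m_j=0$, and we integrate backward from its value at $t_n^-$. The integrating factor $\exp(i\mu X_j^{-1}\Omega_j)$ has modulus one. Its norm is at most $2$ if $\theta_1=n^{-C_A}$ is small enough. This exponent does not grow with $n$, because the earlier modifications are exponentially small. By \eqref{int}, the solution operator has norm at most $n^{C_A}$. Moreover
$$X_l\big(2\operatorname{Re}(\bar Y_lH_l)-m_l\big)=2\operatorname{Re}(\bar f_lH_l).$$
So we have inverted the linearization of $(X_j-i\mu\Omega_j)Y_j$ up to a relative error $n^{C_A}h^{1/2}$.

Add non-carrier components $H^\sharp$ with $|K|\le J^2$, and use the norm $\|g\|+h^{-1/2}\|H^\sharp\|$. Then $\cE(Y+H)-\cE(Y)$ has components $ig_j+\mathcal R_j$ and $h^{-1}\Delta_KH_K^\sharp+\mathcal R_K$. Each term of $\mathcal R_j$ is at least quadratic in $H$, or has a coefficient $O(n^{C_A}h^{1/2})$. On the ball of radius $e^{-n^3}$, the map
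$$(g,H^\sharp)\mapsto(i\mathcal R_j,\,-h\Delta_K^{-1}\mathcal R_K1_{|K|\le J^2})$$
therefore satisfies the hypotheses of Lemma \ref{iter}, by \eqref{dio}. All iterates vanish on the debris before the seeds reach it.
\end{proof}

\begin{lemma}[Seeds at large distance]\label{far}
A seed of generation $n$, with frequency $(\xi,\eta)$ in the original variables, extends to $[t_{n_0}^-,t_n^\flat]$ with negligible error in $L^2$. The extension is supported in the rectangle
$$\Pi_t=\{|x-\eta t|\le|\eta t|/10,\ \ |y-\xi t|\le|\xi t|/2\},$$
and its $H^m$ norm is at most $C_{A,m}e^{-n^3/4}$ for every $m$.
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{far}}]
Write the seed as $a(t,x-\eta t,y-\xi t)e^{i\Theta}$. Then \eqref{eq} becomes
$$ia_t+a_{xy}=\mathcal N(a):=\frac{2\mu\bar a}{1+\mu|a|^2}(\partial_x+i\xi)a\,(\partial_y+i\eta)a .$$
Use the purely spatial Gevrey norm in the variables $(x/L_n,y)$, with $H^2$ in place of the sup norm and $\theta_1=n^{-C_A}$. The group $e^{it\partial_x\partial_y}$ preserves it. On the ball of radius $e^{-n^3/3}$, the map $\mathcal N$ has Lipschitz constant at most $\hat\xi_n^{\,C}e^{-n^3/3}$ from $\rho$ to $\rho'$. Lemma \ref{iter}, applied to Duhamel's formula, gives $a$ in this ball with negligible error.

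To localize $a$, fix $t$ and consider the fixed rectangle $\Pi$ which corresponds to $\Pi_t$ in the moving coordinates. Since $|\xi t|\ge9$, the data at $t_n^\flat$ are supported in $\frac12\Pi$. Take cutoffs $\chi_0,\dots,\chi_J$ that vanish on $\frac12\Pi$ and equal one outside $\frac34\Pi$, with $\chi_j=1$ on $\operatorname{supp}\chi_{j+1}$. The function $\chi_{j+1}a$ has zero data. Up to a negligible error, its source is
$$[\partial_x\partial_y,\chi_{j+1}](\chi_ja)+\chi_{j+1}\mathcal N(\chi_ja).$$
After integration over $[t,t_n^\flat]$, the commutator has norm at most
$$n^{C_A}|t|\Big(\frac1{|\eta t|}+\frac1{L_n|\xi t|}\Big)\le n^{C_A}h .$$
Hence $\|\chi_{j+1}a\|_{(\rho')}\le\frac13\|\chi_ja\|_{(\rho)}+O(e^{-cJ})$, with suprema over this time interval. So $a(t)$ is negligible outside $\frac34\Pi$, and we may cut it off to $\Pi$.
\end{proof}

The rectangles $\Pi_t$ lie in $|y|\ge4$ and satisfy \eqref{cone}. For the four seeds of one generation, $\eta/\hat\eta_{n+1}$ is close to $4,2,-1,-2$. So each rectangle is disjoint from all other parts of the construction.

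It remains to improve the accuracy of each generation as $t\to0$.

\begin{lemma}[Old debris]\label{old}
The debris of generation $m$ can be modified on the intervals $I_n$, $n\ge m^{3/2}$, so that its error in $L^2$ is at most $e^{-2n^B}$ on every $I_n$, $n>m$. The modification is $O(e^{-cJ_m})$ in every $C^r$. It is supported in the spatial projection of the support of the debris during those intervals.
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{old}}]
For $n\le m^{3/2}+2$, the error $O(e^{-cJ_m})$ is already small enough. Let $z_m$ be the debris after its last crossing, in the original variables. Use the spatial Gevrey norm with $\theta_1=\hat\xi_m^{-2}$. In this norm $z_m$ is small and $E(z_m)=O(e^{-cJ_m})$. Define $v_0=0$ and
$$i\partial_tv_{j+1}=i\partial_tv_j-E(z_m+v_j),\qquad v_{j+1}(0)=0 .$$
The right side is a local expression with no time derivative of $v_j$. For $t\ge t_n^-$ and $n\ge m^{3/2}$, this iteration has Lipschitz constant at most $|t_n^-|\,\hat\xi_m^{\,C}J_n^C\le1/3$ from $\rho$ to $\rho'$. So on this interval
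$$\|v_{j+1}-v_j\|\le3^{-j}e^{-cJ_m},\qquad\|E(z_m+v_j)\|\le\hat\xi_n^{\,C}3^{-j}e^{-cJ_m},\qquad j\le J_{n+1}.$$
On the first interval $I_n$ we pass from $0$ to $v_{J_n}$ with a cutoff in time. On each later $I_n$ we pass from $v_{J_{n-1}}$ to $v_{J_n}$. The error there is $O(e^{-cJ_n})$.
\end{proof}

\begin{corollary}\label{app}
There is a continuous, piecewise $C^1$ function $z:[t_{n_0}^-,0)\to H^\infty$ such that on $I_n$
\begin{gather}
\|E(z)\|_{L^2}\le e^{-n^B},\qquad\|\langle(x,y)\rangle^mz\|_{H^m}\le C_{A,m}e^{n^2},\label{a1}\\
|z_x|\le n^{C_4}\alpha_n\hat\xi_n,\qquad|z_y|\le n^{C_4}\alpha_n\hat\eta_n.\label{a2}
\end{gather}
The constant $C_4$ is absolute. The function $z$ has properties (a) and (c) of Theorem \ref{t2}, with blow-up time $0$. Moreover $\sup_t\|z\|_{C^{1/20}}\to0$ as $n_0\to\infty$.
\end{corollary}

\begin{proof}[\textbf{Proof of Corollary \ref{app}}]
Add the pieces constructed above. On $I_n$ they are $Z^n$, the older debris, and the later seeds. Their supports are disjoint except at the crossings treated in Lemma \ref{cross}, so their errors add. This gives \eqref{a1}. Lemma \ref{core}(b) gives \eqref{a2}, because $\alpha_n\hat\xi_n$ and $\alpha_n\hat\eta_n$ increase. Generation $n$ contributes at most $\lambda^C\alpha_n\hat\xi_n^{1/20}\le n^{C_A}\hat\eta_n^{-1/20}$ to the H\"older norm.

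Consider the part of $\cB_1''$ where $|F_1|=1$, outside the strip $|\vartheta|\le\lambda^{-6}$. There
$$z_x=i\alpha_n\hat\xi_n\big(Z_{P_1}e^{i\Theta_{P_1}}-Z_{P_1^*}e^{i\Theta_{P_1^*}}+o(1)\big),\qquad|Z_{P_1}|,|Z_{P_1^*}|=1+o(1).$$
Integrate $|z_x|^2$ over an $x$-interval of length $L_n$ in this region. The cross term is small after an integration by parts. So for $t\in I_n$ and $|y|\le1$, the integral is at least $c\,\alpha_n^2\hat\xi_n^2L_n=c\hat\xi_n/2$. On the other hand $\|\nabla z\|_{L^2}^2\le n^{C_A}\hat\xi_n$. Since $|t|=\hat\xi_n^{-1+o(1)}$ on $I_n$, property (a) follows.

The same lower bound gives the first part of (c). A compact set disjoint from $\Sigma$ meets only finitely many generations, apart from the seeds, which are summable in every $C^r$. This gives the second part.
\end{proof}

\section{Proof of Theorem \ref{t2}}

Fix $B\ge2C_4+30$, then $A$, and then $n_0$ large. Let $z$ be as in Corollary \ref{app}. Let $u_n$ be the solution of \eqref{eq} with $u_n(t_n^-)=z(t_n^-)$, taken backward in time. Let $\tilde u_n$ equal $u_n$ for $t\le t_n^-$, and $z$ afterwards. We show by induction that $u_{n+1}$ exists on $[t_{n_0}^-,t_{n+1}^-]$, and that on this interval
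\begin{equation}\label{cauchy}
\|u_{n+1}-\tilde u_n\|_{H^m}\le\exp\big(C_{A,m}n^{B-1}-\tfrac12n^B\big)\qquad\text{for all }m .
\end{equation}

Consider the largest interval ending at $t_{n+1}^-$ on which $\|u_{n+1}-\tilde u_n\|_{H^3}\le e^{-n}$. By the induction hypothesis, both functions are close to $z$ in $W^{1,\infty}$ there. So they are bounded by $1/4$ and satisfy \eqref{a2} up to a factor $2$.

On $I_j$, $j\le n$, we apply Lemma \ref{energy} in the coordinates $(\beta_jx,y/\beta_j)$, where $\beta_j^2=\hat\xi_j/\hat\eta_j$. This change preserves the equation and the $L^2$ norm. In the new coordinates, both functions satisfy
$$\int_{I_j}\|\nabla\cdot\|_{L^\infty}^2\,dt\le Cj^{2C_4}\alpha_j^2\hat\xi_j\hat\eta_jD_jT_j\le Cj^{2C_4+24}.$$
The sum over $j\le n$ is at most $n^{B-1}$. The error of $\tilde u_n$ is supported in $I_n$. By \eqref{e2} and \eqref{a1},
\begin{equation}\label{L2}
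\|u_{n+1}-\tilde u_n\|_{L^2}\le\exp(Cn^{B-1}-n^B).
\end{equation}
Each change of coordinates multiplies $e_m$ by at most $\hat\xi_n^{\,C(m+1)}$. Thus \eqref{e1} and \eqref{a1} bound $u_{n+1}$ and $\tilde u_n$ in $H^{2m}$ by $\exp(C_{A,m}n^{B-1})$. Interpolation gives \eqref{cauchy}. For $m=3$ this improves the bootstrap assumption. So $u_{n+1}$ continues to $t_{n_0}^-$, and the induction is complete.

By \eqref{cauchy}, the sequence $u_n$ converges to a solution $u\in C([t_{n_0}^-,0):H^\infty)$. The difference $u-z$ is bounded in every $H^m$ up to time $0$, and it is small in $H^3$ if $n_0$ is large. So $u$ inherits (a), (b) and (c) from Corollary \ref{app}.

It remains to prove the decay of the data. For a solution $v$ of \eqref{eq}, the density $|v|^2/(1+\mu|v|^2)$ obeys a conservation law with flux $O(|v||\nabla v|)$. Let $M_m^2$ be its integral against $\langle(x,y)\rangle^{2m}$. By weighted interpolation, justified with truncated weights,
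$$|(M_m^2)'|\le C_mM_m\|\langle(x,y)\rangle^{m-1}\nabla v\|_{L^2}\le C_mM_m^{2-1/m}\|v\|_{H^m}^{1/m}.$$
With \eqref{a1}, this gives $M_m(u_n)\le\exp(C_{A,m}n^{B-1})$. Interpolating with \eqref{L2}, we see that $u_n(t_{n_0}^-)$ converges in $L^2$ with every polynomial weight. Hence $u(t_{n_0}^-)$ is a Schwartz function.

A translation in time by $T=|t_{n_0}^-|<\varepsilon_0$ completes the proof of Theorem \ref{t2}.\qed

\end{document}
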